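\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\numberwithin{algorithm}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\one}{\mathbf{1}}

\title{Exact $1-1/e$ Approximation for Multiple Knapsack-Constrained\\ DR-Submodular Maximization on Distributive Lattices\\ --- And Why a Matroid Requires Randomness ---}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a monotone DR-submodular function on a distributive lattice under $d$ order-consistent knapsack constraints.
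We give a deterministic algorithm with approximation factor $1-1/e$ and running time $n^{O(d)}$.
The best previous factor was $1-1/e-\epsilon$, attained by randomized algorithms, even for set functions with $d\ge2$.
We then ask whether a matroid constraint can be added, and settle this for set functions.
With randomization, the factor $1-1/e$ remains achievable in $n^{O(d)}$ time.
Without randomization it does not: already for a partition matroid and no knapsack, a deterministic $(1-1/e-\epsilon)$-approximation needs $2^{\Omega(\epsilon^{-1/4})}$ value queries, and the factor $1-1/e$ needs $2^{\Omega(n^{1/10})}$ queries.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problem and Result}

Let $P$ be a poset with $n$ elements, and let $\mathcal L$ be the distributive lattice of its ideals.
For $X\in\mathcal L$, let $\adm(X)$ be the set of minimal elements of $P\setminus X$, and put $f(p\mid X)=f(X+p)-f(X)$ for $p\in\adm(X)$.
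A function $f\colon\mathcal L\to\R_+$ is \emph{DR-submodular}~\cite{GP} if
\begin{equation}\label{eq:DR}
f(p\mid X)\ge f(q\mid Y)\qquad(X\subseteq Y,\ p\le q,\ p\in\adm(X),\ q\in\adm(Y)).
\end{equation}
Each $p\in P$ has a cost vector $c(p)\in\R_+^d$, where $d\ge1$, and $c(X)=\sum_{p\in X}c(p)$.
The costs are \emph{order-consistent} if $p\le q$ implies $c(p)\le c(q)$.
Given a monotone DR-submodular $f$ by a value oracle, order-consistent costs, and budgets $b\in\R^d_+$, the problem is
\begin{equation}\label{eq:problem}
\text{maximize } f(X)\quad\text{subject to } X\in\mathcal L,\ c(X)\le b.
\end{equation}
If $P$ is an antichain, this is the maximization of a monotone submodular set function under $d$ knapsack constraints.

For fixed $d$ and $\epsilon>0$, Maehara, Nakashima, and Yamaguchi~\cite{MNY} gave a randomized polynomial-time algorithm for \eqref{eq:problem} with factor $(1-\epsilon)(1-1/e)$.
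Our main theorem removes both the loss and the randomness.

\begin{theorem}\label{thm:main}
Problem~\eqref{eq:problem} has a deterministic $(1-1/e)$-approximation algorithm that runs in $n^{O(d)}$ time.
\end{theorem}

Throughout, time bounds omit a factor polynomial in the bit length of the data and of the oracle answers.
To our knowledge, the factor $1-1/e$ is new even for set functions with $d=2$, and even for randomized algorithms.
No larger constant is possible~\cite{NW,Feige}.
Order-consistency cannot be dropped: without it, a single knapsack admits no constant factor unless 3-SAT has subexponential algorithms~\cite{GP}.

The strongest statement one could hope for would allow a matroid constraint in addition.
It is true for randomized algorithms on set functions, and false for deterministic ones.

\begin{theorem}\label{thm:matroid}
For a monotone submodular function $f\colon 2^P\to\R_+$, one matroid constraint, and $d$ knapsack constraints, there is a randomized $n^{O(d)}$-time algorithm whose output is always feasible and has value at least $(1-1/e)\OPT$, both in expectation and with probability at least $1-2^{-n}$.
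\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $c_0>0$ with the following property.
For every $Q\ge2$ there is a partition matroid of rank $O(\log^5Q)$ on $O(\log^{10}Q)$ elements such that every deterministic algorithm making at most $Q$ value queries returns, for some monotone submodular $f$ with $f(\emptyset)=0$ and $\OPT>0$, an independent set of value at most
\[
\Bigl(1-\frac1e-\frac{c_0}{\log^4Q}\Bigr)\OPT .
\]
\end{theorem}

Theorem~\ref{thm:lower} is unconditional and implies the two query bounds in the abstract.
A partition matroid of rank $k$ can be written as $k$ knapsack constraints, so the theorem also shows that any algorithm as in Theorem~\ref{thm:main} needs $2^{\Omega(d^{1/5})}$ queries.
We leave two points open: we do not extend Theorem~\ref{thm:matroid} to general distributive lattices, and we do not claim that the exponents in Theorem~\ref{thm:lower} are tight.

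\subsection{Background and Motivation}

For monotone submodular set functions, the factor $1-1/e$ is attained deterministically under a cardinality constraint~\cite{NWF} and under one knapsack constraint~\cite{Svi}.
For several knapsacks, Kulik, Shachnai, and Tamir~\cite{KST} obtained $1-1/e-\epsilon$.
Chekuri, Vondr\'ak, and Zenklusen~\cite{CVZ} obtained the same factor with an additional matroid, and \cite{MNY} carried the method of \cite{KST} to distributive lattices.
These algorithms round a fractional solution at random.
They reserve part of the budget for the fluctuation of the costs, and so lose $\epsilon$.
The derandomization in \cite{KST} assumes an oracle for the multilinear extension.
With a value oracle only, Mizrachi, Schwartz, Spoerhase, and Uniyal~\cite{MSSU} gave a deterministic algorithm with a smaller constant factor.

For one matroid, C\u{a}linescu, Chekuri, P\'al, and Vondr\'ak~\cite{CCPV} attained $1-1/e$ with randomization and asked whether a deterministic algorithm can do the same.
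Buchbinder and Feldman~\cite{BF24} achieved $1-1/e-\epsilon$ deterministically with $2^{O(1/\epsilon)}\mathrm{poly}(n)$ queries.
This leaves the following question.

\begin{problem}
Under which knapsack and matroid constraints is the factor $1-1/e$ itself achievable in polynomial time, and when is randomness needed for it?
\end{problem}

For set functions, a fixed number of knapsacks, and at most one matroid, our theorems give the full answer in the value oracle model.
The factor is always achievable, and randomness is needed exactly when general matroids are allowed.
In particular, the question of \cite{CCPV} has a negative answer, and the dependence on $1/\epsilon$ in \cite{BF24} cannot be made polynomial.

\subsection{Proof Outline}

Both algorithms first achieve $(1-1/e)\OPT-O(d)M$, where $M$ is the largest marginal value.
Partial enumeration, as in \cite{Svi,KST}, then pays for the additive term by guessing $O(d)$ elements.

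For Theorem~\ref{thm:main}, we keep a sequence of elements with fractional weights and credit each element with its marginal value over all its predecessors.
The total credit is linear in the weights, so a linear program can make all but $d$ of them integral.
Deleting an element of weight zero only increases the remaining credits.
The whole sequence is thus worth at most $dM$ more than its total credit, and a greedy step can use marginal values over the whole sequence.
The steps are short, and a quadratic penalty in the style of Blackwell~\cite{Bla} keeps the costs balanced.
No multilinear extension is needed.

For Theorem~\ref{thm:matroid}, we run a penalized local search on the \emph{Lov\'asz} extension of a potential of Filmus--Ward type~\cite{FW}.
Because this extension is convex, we can return to a point with at most $2d$ fractional coordinates after each step.

For Theorem~\ref{thm:lower}, an adaptive adversary imitates a function that is not submodular, but only near the queried sets.
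We then complete its answers to a submodular function with a hidden optimum.

\subsection{Other Related Work}

Marginal values along a sequence, which improve under deletions, are used in streaming algorithms~\cite{CGQ}.
Buchbinder and Feldman~\cite{BF18} use vertices of linear programs for derandomization, and Ene and Nguyen~\cite{EN} keep few fractional coordinates to speed up the single knapsack case.
Azar and Gamzu~\cite{AG} balance packing constraints by multiplicative updates.
Deterministic algorithms for non-monotone objectives under a matroid appear in \cite{BF25,CLSZ}.
On distributive lattices, Gottschalk and Peis~\cite{GP} proved the factor $1/2$ for a poset matroid.

Hiding an optimum by symmetry is the standard route to value oracle lower bounds~\cite{NW,Von}.
It applies to randomized algorithms too, so by itself it cannot go below $1-1/e$ here.
We combine it with a resisting oracle in the sense of Nemirovski and Yudin~\cite{NY}.

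\section{Preliminaries}

\subsection{DR-Submodular Function}

An \emph{ideal} is a downward-closed subset of $P$.
By Birkhoff's theorem, every finite distributive lattice is the lattice of ideals of a poset.
If $X$ is an ideal and $q\notin X$, choose a minimal element $q_X$ of $\{p\le q\}\setminus X$.
Then $q_X\in\adm(X)$ and $c(q_X)\le c(q)$.

\begin{lemma}\label{lem:rep}
For ideals $X$ and $O$, we have $\sum_{q\in O\setminus X}f(q_X\mid X)\ge f(O)-f(X)$.
\end{lemma}
\begin{proof}
Add the elements of $O\setminus X$ to $X$ along a linear extension of $P$.
By \eqref{eq:DR}, adding $q$ gains at most $f(q_X\mid X)$.
The total gain is $f(X\cup O)-f(X)\ge f(O)-f(X)$.
\end{proof}

\subsection{Notation}

We write $\OPT$ for the optimal value, $\one$ for the all-one vector, $\one_S$ for the indicator vector of $S$, and $a^+$ for the coordinatewise positive part of $a$.
Norms are Euclidean.
Since $(a+a')^+\le(a^++a')^+$, we have
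\begin{equation}\label{eq:plus}
\|(a+a')^+\|^2\le\|a^+\|^2+2\langle a^+,a'\rangle+\|a'\|^2 .
\end{equation}
An instance is \emph{normalized} if $f(\emptyset)=0$, all marginal values are at most $1$, $b=\one$, and $c(p)\le\one$ for all $p$.
In this case $f\le n$.
Our guarantees for normalized instances are trivial for $n\le1$, so we assume $n\ge2$.

\section{Greedy Algorithm over Admissible Sequences}

The main part of this section proves the following theorem.

\begin{theorem}\label{thm:additive}
On a normalized instance, Algorithm~\ref{alg:greedy} runs in time polynomial in $n$ and $d$ and returns a feasible ideal of value at least $(1-1/e)\OPT-2d-2$.
\end{theorem}

\subsection{Admissible Sequence}

A sequence $\sigma=(p_1,\dots,p_s)$ is \emph{admissible} if $p_i\in\adm(\{p_1,\dots,p_{i-1}\})$ for all $i$.
Its elements form an ideal $X(\sigma)$.
Its \emph{credits} are $w_i=f(p_i\mid\{p_1,\dots,p_{i-1}\})\in[0,1]$, and they sum to $f(X(\sigma))$.
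The next operation is the push-down procedure of \cite{MNY}.

\begin{lemma}\label{lem:push}
For $I\subseteq\{1,\dots,s\}$, one can compute an admissible sequence $\sigma|I=(p_i')_{i\in I}$ inside $X(\sigma)$ whose credits and costs satisfy $w'_i\ge w_i$ and $c(p'_i)\le c(p_i)$.
\end{lemma}
\begin{proof}
Process $i\in I$ in increasing order, and let $Y$ be the ideal built so far.
By induction $Y\subseteq\{p_1,\dots,p_{i-1}\}$, so $p_i\notin Y$.
Put $p_i'=(p_i)_Y$.
Since $p'_i\le p_i$, we have $p'_i\in\{p_1,\dots,p_i\}$, which continues the induction.
The two inequalities follow from \eqref{eq:DR} and order-consistency.
\end{proof}

For $u\in\R^d_+$, let $V(\sigma,u)$ be the optimal value of
\begin{equation}\label{eq:LP}
\max\Bigl\{\sum_i w_ix_i \;:\; x\in[0,1]^s,\ \sum_i x_ic(p_i)\le u\Bigr\}.
\end{equation}
Every vertex of this polytope has at most $d$ fractional coordinates.

\begin{lemma}\label{lem:trim}
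If $u\le(1+1/n)\one$, one can compute a feasible ideal inside $X(\sigma)$ of value at least $V(\sigma,u)-d-1$.
\end{lemma}
\begin{proof}
Scaling a solution by $n/(n+1)$ and using $V(\sigma,u)\le n$, we get $V(\sigma,\one)\ge V(\sigma,u)-1$.
Let $x$ be an optimal vertex for the budget $\one$, and let $I=\{i:x_i=1\}$.
By Lemma~\ref{lem:push}, $X(\sigma|I)$ is feasible and has value at least $\sum_{i\in I}w_i\ge V(\sigma,\one)-d$.
\end{proof}

\subsection{The Algorithm}

\paragraph{Overview of the algorithm.}
Put
\[
N=5dn^5,\qquad \delta=n/N,\qquad \eta=10n^3,\qquad \alpha_\tau=(1-1/N)^{-\tau}.
\]
Each iteration appends one element and releases the budget for a $\delta$-fraction of it.
The released budget $u$ should stay close to $(\tau/N)\one$, and its excess $r$ serves as a price.
A dummy element $\circ$, with marginal value $0$ and cost $0$, stands for doing nothing.

\begin{algorithm}[ht]
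\caption{Greedy algorithm for a normalized instance}\label{alg:greedy}
\begin{algorithmic}[1]
\State $\sigma\gets$ the empty sequence, $u\gets0$.
\For{$\tau=0,1,\dots,N-1$}
\State $X\gets X(\sigma)$, $r\gets(u-(\tau/N)\one)^+$.
\State Choose $p\in\adm(X)\cup\{\circ\}$ maximizing $\alpha_{\tau+1}f(p\mid X)-\eta\langle r,c(p)\rangle$.
\If{$p\ne\circ$}
\State Append $p$ to $\sigma$, and set $u\gets u+\delta c(p)$.
\State Find an optimal vertex $x$ of \eqref{eq:LP}, and set $\sigma\gets\sigma|\{i:x_i>0\}$.
\EndIf
\EndFor
\State Return the ideal given by Lemma~\ref{lem:trim}.
\end{algorithmic}
\end{algorithm}

Let $X_\tau$, $r_\tau$, and $V_\tau$ be the values of $X(\sigma)$, $(u-(\tau/N)\one)^+$, and $V(\sigma,u)$ after $\tau$ iterations.
Let $p^\tau$ be the element chosen next.

\begin{lemma}\label{lem:invariant}
We have $V_{\tau+1}\ge V_\tau+\delta f(p^\tau\mid X_\tau)$ and $f(X_\tau)\le V_\tau+d$.
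\end{lemma}
\begin{proof}
The second claim holds for $\tau=0$, and an iteration with $p^\tau=\circ$ changes neither $\sigma$ nor $u$.
Consider any other iteration.
Extend an old optimal solution by giving $p^\tau$ the weight $\delta$.
The result is feasible for the new program, so the vertex $x$ has value at least $V_\tau+\delta f(p^\tau\mid X_\tau)$.
By Lemma~\ref{lem:push}, the positive coordinates of $x$ remain feasible after the push-down, and the new credits $w'_i$ are no smaller.
This proves the first claim.
At most $d$ of these coordinates are below $1$, so $f(X_{\tau+1})=\sum_i w'_i\le\sum_i w'_ix_i+d\le V_{\tau+1}+d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Let $O$ be optimal, and put $U=(\OPT-d)^+$.
We first show that
\begin{equation}\label{eq:choice}
\alpha_{\tau+1}f(p^\tau\mid X_\tau)-\eta\langle r_\tau,c(p^\tau)\rangle\ \ge\ \frac1n\bigl(\alpha_{\tau+1}(U-V_\tau)-\eta\langle r_\tau,\one\rangle\bigr).
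\end{equation}
If $U=0$, the right-hand side is nonpositive, and the candidate $\circ$ suffices.
Otherwise, list the candidates $q_{X_\tau}$ for $q\in O\setminus X_\tau$, with repetitions, and pad the list to length $n$ with copies of $\circ$.
Their total cost is at most $c(O)\le\one$.
By Lemmas~\ref{lem:rep} and~\ref{lem:invariant}, their total marginal value is at least $U-V_\tau$.
Averaging over the list gives \eqref{eq:choice}.

Define $\Phi_\tau=\alpha_\tau(U-V_\tau)+\frac\eta2\|r_\tau\|^2$.
The entries of $\delta c(p^\tau)-\one/N$ lie in $[-\delta,\delta]$, and $\eta d\delta^2/2=1/N$.
Hence Lemma~\ref{lem:invariant}, \eqref{eq:plus}, and \eqref{eq:choice} give
\begin{align*}
\Phi_{\tau+1}&\le\alpha_{\tau+1}\bigl(U-V_\tau-\delta f(p^\tau\mid X_\tau)\bigr)+\frac\eta2\|r_\tau\|^2+\eta\Bigl\langle r_\tau,\delta c(p^\tau)-\frac\one N\Bigr\rangle+\frac1N\\
&\le\alpha_{\tau+1}\Bigl(1-\frac1N\Bigr)(U-V_\tau)+\frac\eta2\|r_\tau\|^2+\frac1N=\Phi_\tau+\frac1N .
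\end{align*}
Therefore $\Phi_N\le U+1$.
Since $e\le\alpha_N\le4$ and $V_N\le n$, we obtain
\[
V_N\ge(1-1/e)U-1,\qquad \frac\eta2\|r_N\|^2\le1+\alpha_NV_N\le5n .
\]
The second inequality gives $\|r_N\|\le1/n$, so finally $u\le(1+1/n)\one$.
Lemma~\ref{lem:trim} now yields the stated value.

The vector $u$ is a sum of at most $N$ vectors $\delta c(p)$.
Thus every linear program that we solve has polynomial encoding length.
\end{proof}

\subsection{Partial Enumeration}

Let $\mathcal A$ be an algorithm that returns a feasible solution of value at least $(1-1/e)\OPT-K$ on normalized instances, where $K$ is a positive integer.
Put $h=3K$.
For a feasible ideal $T$ with $|T|=h$ and $f(T)>0$, let
\[
P_T=\{q\in P\setminus T: c(q)\le b-c(T),\text{ and } f(p\mid T)\le f(T)/h\text{ for all }p\in\adm(T)\text{ with }p\le q\}.
\]
This set is downward closed in $P\setminus T$.
The \emph{residual instance} has the poset $P_T$, the budgets $b-c(T)$, and the objective
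\[
Z\mapsto \frac{h}{f(T)}\bigl(f(T\cup Z)-f(T)\bigr).
\]
Its marginal values are at most $1$ by \eqref{eq:DR}.
We rescale each positive budget to $1$.
A zero budget can be replaced by $1$, since the corresponding costs vanish on $P_T$.
The residual instance is then normalized.

The enumeration algorithm returns the best of the following candidates: all feasible ideals of size at most $h$, and the ideals $T\cup Z$, where $Z$ is the output of $\mathcal A$ on the residual instance of $T$.
If $P$ is an antichain with a matroid constraint, we also require $T$ to be independent and contract it in the residual instance.

\begin{lemma}\label{lem:enum}
The enumeration algorithm returns a value of at least $\bigl(1-\frac1e+\frac1{30n}\bigr)\OPT$.
This needs the guarantee of $\mathcal A$ in only one call, which is determined by the instance.
\end{lemma}
\begin{proof}
Let $O$ be optimal. We may assume $|O|>h$.
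Starting from $T_0=\emptyset$, obtain $T_i$ by adding to $T_{i-1}$ an element of $O\cap\adm(T_{i-1})$ with the largest marginal value.
Put $T=T_h$.
For $p\in O\cap\adm(T)$ and $i\le h$, the element $p_{T_{i-1}}$ was a candidate in step $i$.
By \eqref{eq:DR}, $f(p\mid T)\le f(T_i)-f(T_{i-1})$.
Summing over $i$ gives $f(p\mid T)\le f(T)/h$.

By Lemma~\ref{lem:rep}, it follows that $\OPT\le nf(T)$, and so we may assume $f(T)>0$.
It also follows that $O\setminus T\subseteq P_T$, so $O\setminus T$ is feasible for the residual instance.
The candidate obtained from $T$ therefore has value at least
\[
f(T)+\Bigl(1-\frac1e\Bigr)(\OPT-f(T))-\frac{K}{h}f(T)=\Bigl(1-\frac1e\Bigr)\OPT+\Bigl(\frac1e-\frac13\Bigr)f(T).
\]
Finally, $1/e-1/3>1/30$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:enum} to Algorithm~\ref{alg:greedy} with $K=2d+2$.
There are $n^{O(d)}$ choices of $T$.
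\end{proof}

\section{Local Search for a Matroid and Multiple Knapsacks}

In this section, $P$ is an antichain, the instance is normalized, and a feasible set must also be independent in a matroid given by an independence oracle.

\subsection{Preliminary}

Let $\Pi$ be the convex hull of the indicator vectors of the independent sets, and put $Cx=\sum_px_pc(p)$.
A \emph{move} is a vector of the form $\one_a$, $-\one_s$, or $\one_a-\one_s$ with $a\ne s$.
We use three standard facts.

\begin{enumerate}
\item[(F1)] For independent sets $I$ and $O$, the vector $\one_O-\one_I$ is a sum of moves $v$ with disjoint supports, each satisfying $\one_I+v\in\Pi$.
For $|I|=|O|$ this is Brualdi's exchange lemma~\cite[Corollary 39.12a]{Sch}.
The general case follows by padding the smaller set with free dummy elements.

\item[(F2)] An optimal vertex of a linear program over $\{z\in\Pi:Cz=u\}$ can be found in polynomial time~\cite{GLS}.
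Such a vertex has at most $2d$ fractional coordinates~\cite{GRSZ}.
Indeed, it lies on a face of $\Pi$ of dimension at most $d$, and every edge of $\Pi$ is parallel to a move.
So at most $2d$ coordinates vary on that face, and the others are integral.

\item[(F3)] Let $g$ be submodular with $g(\emptyset)=0$, and let $\hat g(x)=\int_0^1g(\{p:x_p>\lambda\})\,d\lambda$ be its Lov\'asz extension.
The \emph{greedy vector} $w$ of $x$ lists the marginal values of $g$ along a nonincreasing order of the coordinates of $x$.
It satisfies $\langle w,x\rangle=\hat g(x)$ and $\langle w,z\rangle\le\hat g(z)$ for all $z\in[0,1]^P$~\cite{Lov}.
\end{enumerate}

\subsection{Almost Integral Local Optimum}

\begin{lemma}\label{lem:local}
Let $g$ be monotone and submodular, with $g(\emptyset)=0$ and marginal values at most $2$.
In polynomial time, one can find $S^-\subseteq S^+\subseteq P$ such that $S^-$ is independent, $c(S^-)\le(1+1/n)\one$, $|S^+\setminus S^-|\le2d$, and every feasible $O$ satisfies
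\[
\sum_{a\in O}g(a\mid S^+-a)\le\sum_{s\in S^-}g(s\mid S^--s)+4d+2 .
\]
\end{lemma}

\begin{proof}
Put $\eta=4n^3$ and $\delta=1/(10dn^4)$.
For $x\in\Pi$, define
\[
S^-=\{p:x_p=1\},\quad S^+=\{p:x_p>0\},\quad g^\pm_p=g(p\mid S^\pm-p),\quad r=(Cx-\one)^+ .
\]
Submodularity gives $g_p^+\le g_p^-$.
For a move $v=\one_a-\one_s$, let $\score(v)=g_a^+-g_s^--\eta\langle r,Cv\rangle$.
For the other moves, omit the missing term.

Start from $x=0$, and repeat the following step while some move has $x+\delta v\in\Pi$ and $\score(v)\ge1/n$.
Put $x'=x+\delta v$, let $w$ be the greedy vector of $x'$, and replace $x$ by an optimal vertex of $\max\{\langle w,z\rangle:z\in\Pi,\ Cz=Cx'\}$.
By (F2), we always have $|S^+\setminus S^-|\le2d$.

\emph{Termination.}
Let $\Phi(x)=\hat g(x)-\frac\eta2\|(Cx-\one)^+\|^2$.
Lowering $x_s$ by $\delta$ removes $s$ from level sets that contain $S^--s$, so $\hat g$ drops by at most $\delta g_s^-$.
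Raising $x_a$ by $\delta$ afterwards adds $a$ to level sets inside $S^+-a$, so $\hat g$ rises by at least $\delta g_a^+$.
Together with \eqref{eq:plus}, this gives
\[
\Phi(x')\ge\Phi(x)+\delta\,\score(v)-\eta d\delta^2/2\ge\Phi(x)+\delta/(2n).
\]
By (F3), passing from $x'$ to the vertex does not decrease $\Phi$.
Since $\Phi(0)=0$ and $\hat g\le2n$, there are at most $4n^2/\delta$ steps.
The vector $Cx$ is the sum of the increments $\delta Cv$, so encoding lengths stay polynomial.

Moreover, $\Phi(x)\ge0$ implies $\|r\|\le1/n$.
Hence $c(S^-)\le(1+1/n)\one$, and every score is at most $2+4n^2\sqrt d\le5dn^2$.
The set $S^-$ is independent because $\one_{S^-}\le x\in\Pi$.

\emph{The inequality.}
Write the final point as a convex combination $x=\sum_{i=1}^{n+1}\lambda_i\one_{I_i}$ of independent sets.
Decompose $\one_O-\one_{I_i}$ by (F1) into a set $M_i$ of at most $n$ moves.
If $\lambda_i\ge\delta$ and $v\in M_i$, then $x+\delta v\in\Pi$, and so $\score(v)<1/n$.
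Therefore
\[
\sum_i\lambda_i\sum_{v\in M_i}\score(v)\le1+(n+1)\delta\cdot n\cdot5dn^2\le2 .
\]
Since $g^+\le g^-$ on $O\cap I_i$, the left-hand side is at least
\[
\sum_{a\in O}g_a^+-\sum_{s}x_sg_s^--\eta\langle r,c(O)-Cx\rangle .
\]
Here $\langle r,c(O)-Cx\rangle\le\langle r,\one-Cx\rangle\le0$, and $\sum_sx_sg^-_s\le\sum_{s\in S^-}g_s^-+4d$.
\end{proof}

\subsection{The Potential}

We use a variant of the potential of Filmus and Ward~\cite{FW}.
Let $R_j$ consist of the first $j$ elements of a uniformly random permutation of $P$, and define
\[
f_j(S)=\E[f(S\cap R_j)],\qquad \alpha_j=(1+1/n)^{j-n-1},\qquad G(S)=\sum_{j=1}^n\frac{\alpha_j}{j}f_j(S).
\]
The function $G$ is monotone and submodular.
Its marginal values are at most $\frac1n\sum_{j=1}^n\alpha_j$, and
\[
1\ge\frac1n\sum_{j=1}^n\alpha_j=1-(1+1/n)^{-n}\ge1-\frac1e-\frac1n .
\]

\begin{lemma}\label{lem:potential}
If $S^-\subseteq S^+$ and $O$ is optimal, then
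\[
f(S^-)\ge(1-1/e)\OPT-1-|S^+\setminus S^-|+\sum_{s\in S^-}G(s\mid S^--s)-\sum_{a\in O}G(a\mid S^+-a).
\]
\end{lemma}
\begin{proof}
Deleting a random element of $R_j$ gives a set distributed as $R_{j-1}$.
Hence $\sum_{s\in S}f_j(s\mid S-s)=j(f_j(S)-f_{j-1}(S))$, and
\begin{equation}\label{eq:remove}
\sum_{s\in S^-}G(s\mid S^--s)=\sum_{j=1}^n\alpha_j\bigl(f_j(S^-)-f_{j-1}(S^-)\bigr)=f(S^-)-\frac1n\sum_{j=1}^n\alpha_jf_j(S^-).
\end{equation}
The last step uses $\alpha_{j+1}=(1+1/n)\alpha_j$, $\alpha_{n+1}=1$, $f_0=0$, and $f_n=f$.

Fix $a$.
If $a\in R_j$, let $R'_j=R_j$; otherwise, obtain $R_j'$ by replacing a random element of $R_j$ with $a$.
Then $R'_j$ is distributed as $R_j$ conditioned on $a\in R_j$, and $R'_j-a\subseteq R_j$.
Thus
\[
f_j(a\mid S^+-a)=\frac jn\,\E[f(a\mid (S^+-a)\cap R_j')]\ge\frac jn\,\E[f(a\mid S^+\cap R_j)],
\]
where $f(a\mid S)=0$ for $a\in S$.
Summing over $a\in O$ and over $j$, and using Lemma~\ref{lem:rep}, we get
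\[
\sum_{a\in O}G(a\mid S^+-a)\ge\frac1n\sum_{j=1}^n\alpha_j\bigl(\OPT-f_j(S^-)-|S^+\setminus S^-|\bigr).
\]
Combine this with \eqref{eq:remove} and $\OPT\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Consider a normalized instance and a failure probability $\nu$.
Define $g$ like $G$, but with the expectation replaced by the average over $O(n^4(n+\log(1/\nu)))$ independent permutations, drawn once.
Then $g$ is monotone and submodular.
Each sample has marginal values in $[0,n]$.
By Hoeffding's inequality and a union bound over at most $n2^n$ pairs, with probability at least $1-\nu$ all marginal values of $g$ are within $1/(2n)$ of those of $G$.

If $g(\{p\})>2$ for some $p$, return $\emptyset$; this cannot happen on the good event.
Otherwise, apply Lemma~\ref{lem:local} to $g$.
On the good event, its inequality holds for $G$ with $4d+3$ in place of $4d+2$.
Lemma~\ref{lem:potential} then gives $f(S^-)\ge(1-1/e)\OPT-6d-4$.
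Apply Lemma~\ref{lem:trim} to any ordering of $S^-$, with $u=c(S^-)$.
The result is a subset of $S^-$, is always feasible, and loses at most $d+1$ more.

For a general instance on $n$ elements, use Lemma~\ref{lem:enum} with $K=7d+5$ and $\nu=2^{-n}/30$.
With probability at least $1-\nu$, the factor is at least $1-1/e+1/(30n)$.
Since $\nu\le1/(30n)$, the expected factor is at least $1-1/e$.
\end{proof}

\section{Lower Bound for Deterministic Algorithms}

\paragraph{Overview of the proof.}
The ground set is $P=[k]\times[m]$, with the $k$ \emph{parts} $\{i\}\times[m]$.
A set is independent if it has at most one element in each part, and is a \emph{transversal} if it has exactly one in each.
For $R\subseteq P$, let $t=|R|/k$, and let $\mu(R)$ be the fraction of the parts that $R$ misses.

The usual hard instance answers $1-e^{-t}$ and hides a transversal of value about $1$.
We would like to answer $1-e^{-t}+\epsilon(\mu-e^{-t})$ instead, which lowers every visible transversal by $\epsilon/e$.
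Adding random elements makes $\mu$ decay at the same relative rate as $e^{-t}$, so these answers still leave room for a hidden transversal of value about $1$.
However, they are not submodular: the first element of a part gains less than the second.
The adversary therefore uses a smooth function $\tilde\mu$ that behaves like $\mu$ only at the queried sets.

\subsection{The Adversary}

We let the algorithm first query $\emptyset$ and finally query a transversal $B$ containing its output.
This adds two queries, and we keep writing $Q$ for the bound on their total number.
Put
\begin{gather*}
\theta=\frac1{20},\qquad L=10^4,\qquad\gamma=L^{-2},\qquad\beta=\frac1\gamma\ln\frac{2Q}\gamma,\\
\epsilon=c_1\beta^{-4},\qquad\xi=c_2\epsilon,\qquad U=1-3\theta\epsilon,\qquad K=1+\ln\frac1{3\theta\epsilon},
\end{gather*}
where $c_1,c_2\in(0,1)$ are sufficiently small absolute constants.
Let $m=\lceil2K/\xi\rceil$, and let $k$ be the least multiple of $1/\gamma$ that exceeds $6\xi^{-1}\ln Q$.
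Then $k=O(\log^5Q)$ and $km=O(\log^{10}Q)$.
From now on, the constants in $O(\cdot)$ are absolute and do not depend on $c_1$ or $c_2$.
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $\chi'\le2$.

We work with functions of $z\in[0,1]^P$, identify a set with its indicator vector, and write
\[
z[S]=\frac1k\sum_{p\in S}z_p,\qquad t=z[P],\qquad \partial_p=k\frac{\partial}{\partial z_p}.
\]
For $A\subseteq P$, let $E(A)$ be the union of the parts that $A$ misses, and define
\[
\ell_A(z)=\mu(A)-z[E(A)],\qquad u_A(z)=\frac{|A|}k-z[A].
\]
Thus $\ell_A$ is a linear model of $\mu$ near $A$, and $u_A(R)=|A\setminus R|/k$.

The \emph{levels} are the integers $i$ with $-L\le i\le2/\gamma$; put $s_i=\gamma\max\{i,0\}$.
Each level has a list of \emph{anchors}, initially empty.
When a set $R$ with $|R|\le2k$ is queried, we append an arbitrary subset of $R$ of size $s_ik$ to the list of each level $i$ with $s_ik\le|R|$.
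For the list $A_1,A_2,\dots$ of level $i$, define
\[
\omega_j=e^{-\beta u_{A_j}},\qquad\pi_j=\omega_j\prod_{l<j}(1-\omega_l),\qquad\Psi_i=\sum_j\pi_j\ell_{A_j}.
\]
We average over about $L$ levels just below $t/\gamma$:
\[
W_i(t)=\frac{\chi(t/\gamma-i)-\chi(t/\gamma-i-L)}L,\qquad\tilde\mu=\sum_iW_i(t)\Psi_i .
\]
The weight $W_i$ is nonnegative and vanishes unless $i\gamma<t<(i+L+1)\gamma$.
For $0\le t\le2$, the weights sum to $1$ by telescoping.
Finally, let
\[
\psi=1-\bigl(1-\chi(t-1)\bigr)e^t\tilde\mu-\chi(t-1)e^2,\qquad H=1-e^{-t}(1+\epsilon\psi).
\]
The adversary answers a query $R$ by $\min\{U,H(R)\}$, computed after the anchors of $R$ have been appended.

\begin{lemma}\label{lem:online}
Anchors appended after a query $R$ do not change $H(R)$. Moreover, $\psi(\emptyset)=0$.
\end{lemma}
\begin{proof}
For $t\ge2$, we have $\psi=1-e^2$.
For $t<2$, each level with $W_i(t)\ne0$ has received an anchor $A_j\subseteq R$.
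Then $\omega_j(R)=1$, so $\pi_{j'}(R)=0$ for all $j'>j$.
At $R=\emptyset$, only levels $i<0$ contribute, and there $\Psi_i=\ell_\emptyset=1$.
\end{proof}

From now on, all functions are defined by the final lists.

\begin{lemma}\label{lem:smooth}
For $0\le r\le4$ and $p_1,\dots,p_r\in P$, we have $\partial_{p_1}\cdots\partial_{p_r}\psi=O(\beta^r)$ on $[0,1]^P$.
\end{lemma}
\begin{proof}
Fix a level.
View $\pi_j$ as a multilinear polynomial in the $\omega_l$, and let $\Theta_l=\omega_l\,\partial/\partial\omega_l$.
On such polynomials, $\partial_p$ acts as $\beta\sum_{l:\,p\in A_l}\Theta_l$, and $\Theta_l^2=\Theta_l$.
Toss independent coins with success probabilities $\omega_1,\omega_2,\dots$.
The value $|\Theta_{l_1}\cdots\Theta_{l_r}\pi_j|$ is zero if some index exceeds $j$.
Otherwise, it is the probability that $J=\{j,l_1,\dots,l_r\}$ is the set of the first $|J|$ successes.
For sets $J$ of equal size these events are disjoint, and each $J$ arises from at most $(r+1)^r$ tuples.
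Hence
\begin{equation}\label{eq:coins}
\sum_{j,l_1,\dots,l_r}|\Theta_{l_1}\cdots\Theta_{l_r}\pi_j|\le(r+1)^{r+1},
\end{equation}
and $\sum_j|\partial_{p_1}\cdots\partial_{p_r}\pi_j|=O(\beta^r)$.
For $t\le2$, each $\ell_A$ is affine, with $|\ell_A|\le2$ and $|\partial_p\ell_A|\le1$.
The number of levels and the derivatives of $W_i$ and $\chi$ are $O(1)$.
The product rule proves the claim for $t\le2$, and $\psi$ is constant for $t\ge2$.
\end{proof}

\subsection{The Hidden Optimum}

Call a query $R$ \emph{small} if $|R|\le Kk$.
For a uniformly random transversal $O$ and a small query $R$, the size $|R\cap O|$ is a sum of independent indicators with mean at most $\xi k/2$.
By the Chernoff bound, it exceeds $\xi k$ with probability at most $e^{-\xi k/6}<1/Q$.
We can therefore fix a transversal $O$ with
\begin{equation}\label{eq:hidden}
|R\cap O|\le\xi k\qquad\text{for all small queries }R.
\end{equation}
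Since $K\ge3$, the same bound holds for all anchors.
Put $D=\frac1k\sum_{a\in O}\partial_a$, so that $Dt=1$ and $D\ell_A=-\mu(A)$.

\begin{lemma}\label{lem:queries}
We have $\psi(B)\ge1$, and $D\psi(R)\le\theta/2$ for every query $R$.
\end{lemma}
\begin{proof}
For $t\ge2$ we have $D\psi=0$, so let $t<2$.
All functions below are evaluated at $R$.
Fix a level $i\le t/\gamma$ and one of its anchors $A$.

A part missed by $A$ is either missed by $R$ or contains an element of $R\cap E(A)$.
A part missed by $R$ is either missed by $A$ or contains an element of $A\setminus R$.
Also, $z[E(A)]\le|R\setminus A|/k=t-s_i+u_A$.
These three facts give
\begin{equation}\label{eq:model}
\mu(R)-(t-s_i)-2u_A\le\ell_A\le\mu(R),\qquad \ell_A+D\ell_A=-z[E(A)]\ge-(t-s_i)-u_A .
\end{equation}
Some anchor of this level is contained in $R$, so $\sum_j\pi_j=1$.
Separating the anchors with $u_{A_j}>\gamma$, we find
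\[
\sum_j\pi_ju_{A_j}\le\gamma+2Qe^{-\beta\gamma}=2\gamma .
\]
On the polynomials $\pi_j$, the operator $D$ acts as $\beta\sum_l(|A_l\cap O|/k)\Theta_l$.
By \eqref{eq:coins} and \eqref{eq:hidden}, $\sum_j|D\pi_j|\le4\beta\xi$.
Averaging \eqref{eq:model} with the weights $\pi_j$ now gives
\begin{equation}\label{eq:level}
\mu(R)-(t-s_i)-4\gamma\le\Psi_i\le\mu(R),\qquad\Psi_i+D\Psi_i\ge-(t-s_i)-2\gamma-8\beta\xi .
\end{equation}
In particular, $\tilde\mu\le\mu(R)\le1$.
For $R=B$ we get $\tilde\mu\le0$, and hence $\psi(B)=1-e\tilde\mu\ge1$.

Let $i_0=\lfloor t/\gamma\rfloor$.
Only the weights $W_{i_0}$ and $W_{i_0-L}$ can have a nonzero derivative at $t$.
Since $\Psi_{i_0}\ge\mu(R)-5\gamma$ and $\Psi_{i_0-L}\le\mu(R)$ by \eqref{eq:level},
\[
\sum_iW_i'(t)\Psi_i=\frac{\chi'(t/\gamma-i_0)}{L\gamma}(\Psi_{i_0}-\Psi_{i_0-L})\ge-\frac{10}L .
\]
Every level with $W_i(t)>0$ has $t-s_i\le(L+1)\gamma$.
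Therefore $\tilde\mu+D\tilde\mu\ge-(L+3)\gamma-10/L-8\beta\xi$, and
\begin{align*}
D\psi&=-\bigl(1-\chi(t-1)\bigr)e^t(\tilde\mu+D\tilde\mu)-\chi'(t-1)(e^2-e^t\tilde\mu)\\
&\le e^2\bigl((L+3)\gamma+10/L+8\beta\xi\bigr)\le\theta/2 .\qedhere
\end{align*}
\end{proof}

\subsection{Submodular Completion}

It remains to find a submodular function that agrees with the answers and takes the value $U$ at $O$.
Write $z=(v,w)$ with $v\in[0,1]^{P\setminus O}$ and $w\in[0,1]^O$, and put $s=z[P\setminus O]$ and $o=z[O]$.
Then $H=1-e^{-s}\varphi$, where $\varphi=e^{-o}(1+\epsilon\psi)$.
The linearization of $\varphi$ in $w$ at $w=0$ is
\[
\bar\varphi=(1-o)\bigl(1+\epsilon\psi(v,0)\bigr)+\frac\epsilon k\sum_{a\in O}w_a\,\partial_a\psi(v,0).
\]
Put $y=D\psi(v,0)$, so that $\bar\varphi(v,\one)=\epsilon y$.

We pass from $\varphi$ to $\bar\varphi$ in the strip $\xi\le o\le2\xi$, and correct the slope so that the value at $w=\one$ is constant.
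Define
\[
\zeta(o)=1-\chi\Bigl(\frac o\xi-1\Bigr),\qquad\rho(y)=y\,\chi\Bigl(\frac y\theta-1\Bigr),\qquad\kappa(o)=\int_0^o\frac{\min\{1,(\lambda/\xi-1)^+\}}{1-3\xi/2}\,d\lambda .
\]
We have $\rho(y)=0$ for $y\le\theta$ and $3\theta-y+\rho(y)\ge\theta$ for all $y$, and $\rho',\rho''$ are bounded.
The function $\kappa$ vanishes on $[0,\xi]$, satisfies $\kappa''\ge1/\xi$ on $(\xi,2\xi)$, and is affine on $[2\xi,1]$.
Also $\kappa(1)=1$ and $0\le\kappa'\le2$.
Let
\[
\Xi=\bar\varphi+\zeta(o)(\varphi-\bar\varphi)-\epsilon o\rho(y)+\epsilon\kappa(o)\bigl(3\theta-y+\rho(y)\bigr),\qquad F=1-e^{-s}\Xi .
\]
Substitution gives
\begin{equation}\label{eq:ends}
\Xi(v,0)=\varphi(v,0),\qquad\Xi(v,\one)=3\theta\epsilon .
\end{equation}

\begin{lemma}\label{lem:submodular}
The restriction of $F$ to $\{0,1\}^P$ is monotone and submodular.
\end{lemma}
\begin{proof}
The function $F$ is continuously differentiable, and only its second derivatives in $w$ can jump, at $o=\xi$ and $o=2\xi$.
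It thus suffices to show that $\Gamma=e^{-s}\Xi$ has nonpositive first derivatives and nonnegative second derivatives.
Below, $a,a'\in O$ and $p,p'\notin O$, and $\partial^*$ is any product of at most two operators $\partial_p$.

By Lemma~\ref{lem:smooth}, all derivatives of $\varphi$ of order at most four are $O(1+\epsilon\beta^4)=O(1)$.
Taylor's theorem in $w$ gives
\[
\partial^*(\varphi-\bar\varphi)=O(o^2),\qquad\partial^*\partial_a(\varphi-\bar\varphi)=O(o),\qquad\partial_a\partial_{a'}(\varphi-\bar\varphi)=O(1).
\]
Since $\zeta$ vanishes for $o\ge2\xi$, $\zeta'=O(1/\xi)$, and $\zeta''=O(1/\xi^2)$, we obtain
\begin{equation}\label{eq:glue}
\partial^*\partial_a\bigl[\zeta\cdot(\varphi-\bar\varphi)\bigr]=O(\xi),\qquad\partial_a\partial_{a'}\bigl[\zeta\cdot(\varphi-\bar\varphi)\bigr]=O(1).
\end{equation}

\emph{Two elements of $O$.}
For $o<\xi$, we have $\partial_a\partial_{a'}\Xi=\partial_a\partial_{a'}\varphi=e^{-o}(1+O(\epsilon\beta^2))>0$.
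For $\xi<o<2\xi$, \eqref{eq:glue} gives $\partial_a\partial_{a'}\Xi\ge\epsilon\theta/\xi-O(1)$, which is positive for small $c_2$.
For $o>2\xi$, the function $\Xi$ is affine in $w$.
Hence $\partial_a\partial_{a'}\Gamma\ge0$.

\emph{One element of $O$.}
Write $\partial_a\Xi=-1+\Delta_a$, where
\[
\Delta_a=\epsilon(\partial_a\psi-\psi)(v,0)+\partial_a\bigl[\zeta\cdot(\varphi-\bar\varphi)\bigr]-\epsilon\rho(y)+\epsilon\kappa'(o)\bigl(3\theta-y+\rho(y)\bigr).
\]
By Lemma~\ref{lem:smooth}, $y=O(\beta)$, $\partial_py=O(\beta^2)$, and $\partial_p\partial_{p'}y=O(\beta^3)$.
Hence $\partial^*\rho(y)=O(\beta^4)$.
With \eqref{eq:glue}, this gives $|\partial^*\Delta_a|=O(\epsilon\beta^4+\xi)\le1/10$ for small $c_1$.
Consequently, $\Gamma_a:=-\partial_a\Gamma=e^{-s}(1-\Delta_a)$ satisfies
\begin{equation}\label{eq:signs}
\Gamma_a>0,\qquad\partial_p\Gamma_a<0,\qquad\partial_p\partial_{p'}\Gamma_a>0 .
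\end{equation}
In particular, $\partial_a\Gamma<0$ and $\partial_p\partial_a\Gamma>0$.

\emph{No element of $O$.}
Integrating from $w$ to $\one$ and using \eqref{eq:ends}, we get
\[
\Gamma(v,w)=3\theta\epsilon e^{-s}+\frac1k\sum_{a\in O}(1-w_a)\int_0^1\Gamma_a\bigl(v,w+\lambda(\one-w)\bigr)\,d\lambda .
\]
Now \eqref{eq:signs} gives $\partial_p\Gamma<0$ and $\partial_p\partial_{p'}\Gamma>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $f(R)=\min\{U,F(R)\}$.
Truncation preserves monotone submodularity, so $f$ is monotone and submodular by Lemma~\ref{lem:submodular}.
By \eqref{eq:ends} and Lemma~\ref{lem:online}, $f(\emptyset)=0$ and $f(O)=U$.
Hence $\OPT=U$.

We check that $f$ agrees with every answer.
If $R$ is a small query, then $o\le\xi$ by \eqref{eq:hidden}, so $\zeta=1$ and $\kappa=0$.
Lemmas~\ref{lem:smooth} and~\ref{lem:queries} give $y\le D\psi(R)+O(\beta^2\xi)\le\theta$, so $\rho(y)=0$.
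Thus $\Xi=\varphi$ and $F(R)=H(R)$.

Now let $R$ be a query that is not small.
Any set of size at least $(K-1)k\ge2k$ has $H\ge1-e^{-(K-1)}=U$.
This applies to both $R$ and $R\setminus O$.
So $H(R)\ge U$ and $F(R)\ge F(R\setminus O)=H(R\setminus O)\ge U$, and both the answer and $f(R)$ equal $U$.

The algorithm is deterministic, so on input $f$ it makes the same queries and returns a subset of $B$.
By Lemma~\ref{lem:queries}, $f(B)\le H(B)\le1-(1+\epsilon)/e$.
Its approximation factor is therefore at most
\[
\frac{1-1/e-\epsilon/e}{1-3\epsilon/20}\le1-\frac1e-\frac\epsilon4 .
\]
Since $\epsilon=c_1\beta^{-4}$ and $\beta=O(\log Q)$, the theorem follows.
\end{proof}

\end{document}
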